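\documentclass{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathbf D}
\newcommand{\E}{\mathbf E}
\newcommand{\W}{\mathbf W}
\newcommand{\Et}{\widetilde{\mathbf E}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ba}{\bar{\mathfrak a}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
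\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\Sel}{\mathrm{Sel}}

\title{Perrin-Riou's logarithm and supersingular Selmer groups in $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R23; 11F80, 11S25}

\begin{document}

\begin{abstract}
Let $K_\infty/K$ be an infinitely ramified $p$-adic Lie extension of a $p$-adic field, of any dimension and not necessarily abelian. We construct Perrin-Riou's big logarithm and big exponential along $K_\infty/K$, and prove their interpolation formulas and the explicit reciprocity law. They are defined over microlocalizations of the Iwasawa algebra, in every direction on which the Sen operator does not vanish. The main input is that, for such coefficients, Galois cohomology vanishes along a circle of the Fargues--Fontaine curve. As an application, we extend the plus and minus local conditions to all $p$-adic Lie towers. This gives an asymptotic formula for the Selmer corank of an elliptic curve over $\QQ$ with $a_p=0$ in any $p$-adic Lie extension of a number field with finitely many ramified primes.
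\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is local Iwasawa theory along an arbitrary $p$-adic Lie tower. Let $K$ be a finite extension of $\QQ_p$, and let $K_\infty/K$ be an infinitely ramified Galois extension whose group $\Gamma$ is a $p$-adic Lie group. Given a crystalline representation $V$ of $G_K$, we want to interpolate the Bloch--Kato maps of $V\otimes M$ as $M$ runs through the Artin representations of $\Gamma$. We use the fact that a highly ramified irreducible representation of a small open subgroup of $\Gamma$, however large its dimension, is congruent to a sum of copies of one character. This congruence is enough to cut the Fargues--Fontaine curve open.

\subsection{$p$-adic Lie towers and Iwasawa theory}

For the cyclotomic tower, the interpolation is given by Perrin-Riou's big exponential \cite{PR}, whose reciprocity law is proved in \cite{Col}. There are versions for the compositum of the cyclotomic and unramified towers \cite{LoZ}, and for analytic representations over Lubin--Tate towers \cite{BF,SV}. These constructions use a coordinate on the tower and a Fourier transform on an abelian group. Neither is available in general.

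Berger and Colmez \cite{BC} proposed locally analytic vectors as a replacement for the coordinate. Gao, Porat and Poyeton \cite{GPP} describe the pro-analytic vectors of $\B_{\dR}^+(K_\infty)$ through lifts of the Sen operator, and decompletion on the whole curve is studied in \cite{ALRS}. Reciprocity laws and Perrin-Riou's exponential are among the applications that motivate \cite{GPP}. That article also announces work of Ponsinet, Rodrigues Jacinto and Steingart on Iwasawa theory for general towers, which we have not seen.

The lack of a local theory is felt in a basic global problem. At ordinary primes, control theorems \cite{Gre} and Harris's estimate \cite{Har} describe the growth of Selmer coranks in $p$-adic Lie towers. At supersingular primes the usual control theorem fails. It is repaired by the plus and minus local conditions of Rubin \cite{Rub} and Kobayashi \cite{Kob}, which have been extended to various abelian towers \cite{IP,Kim,LS,BKO,BKNO,FL}. Lei and Zerbes \cite{LZ} define signed Selmer groups for any tower containing the cyclotomic one. We know of no control theorem or growth formula for general towers.

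\begin{question}\label{q}
Can the Bloch--Kato maps be interpolated along an arbitrary $p$-adic Lie tower? In particular, how do Selmer groups grow in such a tower at supersingular primes?
\end{question}

\subsection{From the Fargues--Fontaine curve to an annulus}

We do not decomplete the period rings. We localize the coefficients instead, as follows. Filtered modules are defined in \S\ref{ss:filt}.

\begin{definition}\label{def:sect}
Let $j\ge0$ and $N=p^{j+6}$. A character $\eta\colon G_K\to\ZZ/p^{j+7}$ is \emph{$j$-ramified} if the image of the ramification group $G_K^{2e_K}$ contains $p^j$. A filtered $G_K$-module $M$ is \emph{sectorial} if there are an integer $j$, a $j$-ramified $\eta$ and a $\ZZ_p$-linear automorphism $X$ of $M$ such that, for all $i$,
\[
XM^i=M^{i+1},\qquad pM^i\subset M^{i+N},\qquad g=(1+X)^{\eta(g)}\ \text{ on }M^i/M^{i+N}\quad(g\in G_K).
\]
We say that $M$ has \emph{level $n$} if it is a finite-dimensional $\QQ_p$-vector space and $pM^i=M^{i+r_n}$ for all $i$, where $r_n=p^{n-1}(p-1)$.
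\end{definition}

\begin{example}\label{ex:sect}
Fix $j$ and replace $K$ by a high enough layer of the tower, so that $\Gamma$ is uniform. Call a surjection $\eta\colon\Gamma\to\ZZ/p^{j+7}$ a \emph{direction}.
\begin{enumerate}
\item (Proposition \ref{prop:sen}.) The proportion of directions that are not $j$-ramified tends to $0$ as $j\to\infty$. If the inertia subgroup of $\Gamma$ is open, there are none for large $j$.
\item (\S\ref{ss:ring}.) Choose generators $g_1,\dots,g_d$ of $\Gamma$ with $\eta(g_1)=1$ and $\eta(g_i)=0$ for $i>1$. The Iwasawa algebra $\Lambda$ has a microlocalization $\Lambda_\eta$, a noncommutative ring of functions on the \emph{sector}
\[
|p|,\ |g_2-1|,\ \dots,\ |g_d-1|\ \le\ |g_1-1|^N\ne0 .
\]
If $\eta$ is $j$-ramified, all finitely generated $\Lambda_\eta$-modules are sectorial. Allowing unbounded functions gives the Robba ring $\mathcal R_\eta$ of the sector.
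\item (Proposition \ref{prop:artin}.) Let $n\ge j+7$. Every irreducible $\QQ_p$-representation of $\Gamma/\Gamma^{p^n}$ that is nontrivial on $\Gamma^{p^{n-1}}$ is a quotient of $\mathcal R_\eta$ for some $\eta$. It is sectorial of level $n$ if $\eta$ is $j$-ramified.
\end{enumerate}
\end{example}

The Fargues--Fontaine curve is obtained from an annulus by gluing its two boundary circles along Frobenius. We show that sectorial modules have no Galois cohomology on these circles, so that the gluing can be ignored.

\begin{theorem}[Theorem \ref{thm:cut} and Proposition \ref{prop:semilinear}]\label{thm:A}
If $M$ is sectorial, then $H^1(K,M)$ equals the Galois cohomology of the $M$-valued functions on an annulus. In particular, $H^1(K,M)$ is functorially a module over $\mathcal O_{K_0}$, where $K_0$ is the maximal unramified subfield of $K$. If $M$ is de Rham of level $n$, then $\exp_M$ is $\varphi^n$-semilinear and $\exp^*_M$ is $\varphi^{-n}$-semilinear for this structure.
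\end{theorem}

Crystalline periods are functions on the annulus, so they also act on cohomology. This gives our main local result.

\begin{theorem}[Theorem \ref{thm:PR} and Corollary \ref{cor:PR}]\label{thm:B}
In the situation of Example \ref{ex:sect}, let $\eta$ be $j$-ramified. Then $P_\eta=H^1(K,\Lambda_\eta)$ is a projective $\Lambda_\eta$-module of rank $[K:\QQ_p]$. For every crystalline $V$ with Hodge--Tate weights $\ge0$ there is a natural $\Lambda$-linear map
\[
\mathcal L_V\colon H^1_{\mathrm{Iw}}(K_\infty,V)\longrightarrow \D_{\cris}(V)\otimes_{K_0}(P_\eta\otimes_{\Lambda_\eta}\mathcal R_\eta)
\]
whose specialization at each Artin representation $M$ of level $n$ in the sector satisfies
\[
\exp^*_{V\otimes M}(z_M)=(\varphi^{-n}\otimes\exp^*_M)\bigl(\mathcal L_V(z)_M\bigr).
\]
\end{theorem}

Theorem \ref{thm:PR} also gives the big exponential, the interpolation of $\exp$ and $\exp^*$ at de Rham twists, and the reciprocity law. No Gauss sums or factorials appear, because $V$ is compared with the trivial representation, whose cohomology is $P_\eta$.

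\subsection{An arithmetic application}

Let $F$ be a number field and $F_\infty/F$ a Galois extension, unramified outside a finite set, whose group $G$ is a $p$-adic Lie group of dimension $d\ge1$. Let $G_0$ be an open normal uniform subgroup and $F_n$ the fixed field of $G_0^{p^n}$. For an abelian variety $A/F$, write $\sel(F_n)$ for the $\ZZ_p$-corank of $\Sel_{p^\infty}(A/F_n)$. We say that $A$ has \emph{period $f$} if, at each prime above $p$, the weight one part of the Hodge--Tate decomposition of $\C\otimes V_pA$ is defined over the unramified field $\QQ_{p^f}$.

\begin{theorem}[Proved in \S\ref{ss:global}]\label{thm:C}
If $A$ has period $f$, there are real numbers $c_i\ge0$, indexed by $i\in\ZZ/f$, such that
\[
\sel(F_n)=c_{n\bmod f}\,[F_n:\QQ]+o(p^{dn}).
\]
\begin{enumerate}
\item If every inertia subgroup of $G$ above $p$ is finite or open, then the $c_i$ are rational and the error is $O(p^{(d-1)n})$.
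\item Let $A$ be an elliptic curve over $\QQ$ with good reduction at $p$ and $a_p=0$, and let $f=2$. Suppose that all primes above $p$ are infinitely ramified in $F_\infty$, and that the weak Leopoldt condition $\dim H^2(G_{F_n,S},V_pA)=o(p^{dn})$ holds. Then $c_0+c_1\le1$.
\end{enumerate}
\end{theorem}

Here $S$ consists of the places above $p\infty$, those of bad reduction, and those ramified in $F_\infty$.

\begin{example}
\begin{enumerate}
\item Potentially ordinary abelian varieties, toric parts allowed, have period $1$. If $A/\QQ$ is an elliptic curve with good reduction and $a_p=0$, then $\ZZ_{p^2}$ acts on $T_pA$, commuting with $G_{\QQ_{p^2}}$. The weight one part is an eigenline, so $A$ has period $2$. Thus the formula applies to every elliptic curve over $\QQ$, at every semistable prime $p\ge5$, in every tower $F_\infty/F$.
\item It also applies to abelian varieties with complex multiplication by a field unramified at $p$.
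\item Both hypotheses on the tower in (2) hold if $F_\infty\supset F(A[p^\infty])$; see \cite{CS} and \cite{Har}.
\item For a CM elliptic curve over $\QQ$ and the anticyclotomic tower at a good inert prime $p\ge5$, one has $\{c_0,c_1\}=\{\frac1{p+1},\frac p{p+1}\}$ by \cite{AH}. So the periodicity is necessary, and the bound in (2) is attained.
\end{enumerate}
\end{example}

\begin{remark}
These results do not settle all of Question \ref{q}. The map $\mathcal L_V$ is constructed after a finite base change and only on the sectors, which miss the representations of small conductor. Theorem \ref{thm:C} does not cover all non-ordinary abelian varieties, and we do not prove that the $c_i$ vanish in any new case.
\end{remark}

Several tools have earlier models. The estimates of \S\ref{ss:proof} are close to those of \cite{Sen69,CC}. Period rings with coefficients near the boundary of weight space appear in \cite{Bel}, and a cyclotomic regulator defined only near highly ramified characters appears in \cite{RJ}. The ring $\mathcal R_\eta$ is a relative of the partial Robba rings of \cite{Zab}.

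\subsection{Structure of the article}

Section 2 proves the vanishing theorem. Section 3 constructs the sectors of a tower and proves a dimension estimate for their Artin representations. Section 4 contains Theorems \ref{thm:A} and \ref{thm:B}. Section 5 defines the signed local conditions and proves Theorem \ref{thm:C}.

\subsection{Notation and conventions}

\subsubsection{$p$-adic Hodge theory}\label{ss:hodge}
We write $e_K$ for the absolute ramification index, $I_K$ for inertia, and $G_K^u$ for the upper numbering filtration. Cohomology is continuous, and unmarked tensor products are over $\ZZ_p$. The cyclotomic character $\chi$ has weight $1$. Let $\C$ be the completion of $\overline K$, and let $v$ be the valuation of $\C^\flat$ with $v(p^\flat)=1$. Put $\W=W(\mathcal O_{\C^\flat})[1/[p^\flat]]$.

Intervals are closed, lie in $(0,\infty)$ and have rational endpoints; we write $s$ for $[s,s]$. Let $\B_J$ be the completion of $\W[1/p]$ for
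\[
v_J\Bigl(\sum p^k[x_k]\Bigr)=\min_{s\in J}\,\inf_k\,\bigl(k+v(x_k)/s\bigr),
\]
and let $\B=\varprojlim_J\B_J$. We use the following facts from \cite{Ber,FF}. First, $\B_e=\B[1/t]^{\varphi=1}$. Second, if $J\cap p^{\ZZ}=\{p^n\}$, then $\varphi^{-n}$ extends to a continuous map $\iota_n\colon\B_J\to\B_{\dR}^+$, and
\begin{equation}\label{eq:pole}
0\to\B_J\to\B_J[1/t]\xrightarrow{\ \iota_n\ }\B_{\dR}/\B_{\dR}^+\to0
\end{equation}
is exact. Third, if $V$ is crystalline with weights $\ge0$, the comparison isomorphism restricts to
\begin{equation}\label{eq:comp}
\B\otimes V\subset\B\otimes_{K_0}\D_{\cris}(V).
\end{equation}

For a de Rham representation $U$, the map $\exp_U\colon\D_{\dR}(U)\to H^1(K,U)$ is the connecting map of $0\to\QQ_p\to\B_e\to\B_{\dR}/\B_{\dR}^+\to0$ tensored with $U$ \cite{BK}. The map $\exp_U^*\colon H^1(K,U)\to\Fil^0\D_{\dR}(U)$ is characterized by $z=\exp_U^*(z)\cup\log\chi$ in $H^1(K,\B_{\dR}\otimes U)$ \cite{Kat}.

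\subsubsection{Filtered modules}\label{ss:filt}
A \emph{filtered $G_K$-module} is a $\ZZ_p[G_K]$-module $M$ with an exhaustive decreasing filtration by submodules $(M^i)_{i\in\ZZ}$ such that $pM^i\subset M^{i+1}$, each $M/M^i$ is a discrete $G_K$-module, and $M=\varprojlim M/M^i$. Morphisms are equivariant and \emph{bounded}: they lower the filtration by at most a constant. We call $M$ \emph{Banach} if $p$ has a bounded inverse on it. If $M$ is sectorial and $G_K$ acts on a lattice $T$ trivially modulo $p$, then $T\otimes M$ is sectorial.

An additive map $u$ of valued groups \emph{gains} $\alpha$ if $v(ux)\ge v(x)+\alpha$ for all $x$. It is \emph{invertible with loss} $\alpha$ if it is bijective and $u^{-1}$ gains $-\alpha$. If $u$ gains $0$ and is invertible on a closed subgroup and on the quotient, with losses $\alpha,\alpha'\ge0$, then $u$ is invertible with loss $\alpha+\alpha'$.

An inverse system $(Q_i)_{i\in\ZZ}$ is \emph{$c$-null} if all maps $Q_i\to Q_{i-c}$ vanish. An extension of a $c$-null system by a $c'$-null system is $(c+c')$-null.

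\section{Vanishing of cohomology on a circle}

\subsection{The vanishing theorem}

For $c\in\QQ$, let $\fa(c)=[x]W(\mathcal O_{\C^\flat})$ with $v(x)=c$, and let $\ba(c)=x\mathcal O_{\C^\flat}$. Both $\W$ and $\W/\fa(c)$ are flat over $\ZZ_p$. Hence for any $\ZZ_p$-modules $M'\subset M$,
\begin{equation}\label{eq:flat}
(\fa(c)\otimes M)\cap(\W\otimes M')=\fa(c)\otimes M'\quad\text{in }\W\otimes M.
\end{equation}
For an interval $I$ put $c_I(i)=\max_{s\in I}is$. For a filtered $G_K$-module $M$ define
\[
\Fil^i_I=\sum_{k\in\ZZ}\fa\bigl(c_I(i-k)\bigr)\otimes M^k,\qquad \W_I(M)=\varprojlim_i\,(\W\otimes M)/\Fil_I^i .
\]
This is a filtered $G_K$-module and a $\W$-module, functorially in $M$. Frobenius gives an isomorphism $\W_I(M)\cong\W_{pI}(M)$. We fix the radius
\[
\tau=\frac1{p-1}+\frac12=\frac p{p-1}-\frac12 .
\]

\begin{theorem}\label{thm:van}
If $M$ is sectorial, then $H^q(K,\W_\tau(M))=0$ for all $q\ge0$.
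\end{theorem}

\subsection{Reductions}

Let $j$, $N$, $\eta$ and $X$ be as in Definition \ref{def:sect}. Since $I_K$ has $p$-cohomological dimension one, $\eta|_{I_K}$ lifts to a character $\tilde\eta\colon I_K\to\ZZ_p$. Let $H$ be its kernel and $p^h\ZZ_p$ its image, so that $h\le j$. Let $\gamma\in I_K/H$ satisfy $\tilde\eta(\gamma)=p^h$, and put $\Et=(\C^\flat)^H$.

For a complete valued $\FF_p$-vector space $Z$ with an isometric action of $\gamma$, let $Y(Z)$ be the space of series $\sum_{k\in\ZZ}z_kX^k$ with $v(z_k)/\tau+k\to\infty$ as $|k|\to\infty$. We give it the valuation $\min_k(v(z_k)/\tau+k)$ and the operator
\[
\Delta=(1+X)^{p^h}\gamma-1 .
\]

\begin{proposition}\label{prop:key}
The operator $\Delta$ is invertible on $Y(\Et)$ with loss $c=3p^{j+2}$.
\end{proposition}

The loss depends only on $j$, and not on $K$ or $\eta$. This uniformity is what will let us handle noncommutative towers.

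\begin{proof}[Proof that Proposition \ref{prop:key} implies Theorem \ref{thm:van}]
\emph{Step 1: a model.} Let $M_0=\FF_p((X))$, with its $X$-adic filtration and with $I_K$ acting by $(1+X)^{\tilde\eta}$. Then
\[
Q_i:=(\W\otimes M_0)/\Fil_\tau^i=\bigoplus_{k\in\ZZ}\C^\flat/\ba((i-k)\tau)\cdot X^k .
\]
The field $\Et$ is perfect, so each of its finite extensions contains elements of trace $1$ and valuation greater than $-\tau$. Averaging against such elements, as in \cite[\S3.2]{Tat}, shows two things. The system $H^q(H,Q_i)$ is $1$-null for $q>0$. Also, $Q_i^H\to Q_{i-1}^H$ factors through the submodule $Y/Y^{i-1}$, where $Y=Y(\Et)$ and $Y^i$ is its part of valuation $\ge i$.

The cohomology of $I_K/H$ on $Y/Y^i$ is the kernel and cokernel of $\Delta$, which are $c$-null by Proposition \ref{prop:key}. So $H^q(I_K/H,Q_i^H)$ is $(c+1)$-null, and $H^q(I_K,Q_i)$ is $(c+2)$-null by Hochschild--Serre. The exact sequences $0\to\Fil_\tau^i/\Fil_\tau^{i+N}\to Q_{i+N}\to Q_i\to0$ now show that
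\begin{equation}\label{eq:window}
H^q(I_K,\Fil_\tau^i/\Fil_\tau^{i+N})\ \text{ is $(2c+4)$-null for all }q.
\end{equation}

\emph{Step 2: comparison with $M$.} For any filtered module, $\Fil_\tau^i$ is the quotient of $\bigoplus_k\fa((i-k)\tau)\otimes M^k$ obtained by identifying the copies of $\fa((i-k)\tau)\otimes M^{k+1}$ in the summands $k$ and $k+1$. Indeed, by \eqref{eq:flat}, the first term of any relation can be moved to the next summand. Moreover $\Fil_\tau^{i+N}=\sum_k\fa((i-k)\tau)\otimes M^{k+N}$. Thus the inverse system $(\Fil_\tau^i/\Fil_\tau^{i+N})_i$ depends only on the inverse system $(M^k/M^{k+N})_k$, in a way that commutes with direct sums.

Now let $M$ be sectorial, and lift an $\FF_p$-basis of $M^0/M^1$ to elements $m_\alpha\in M^0$. The $X^km_\alpha$ form a basis of $M^k/M^{k+N}$ over $\FF_p[X]/X^N$. Hence $(M^k/M^{k+N})_k$ is $I_K$-equivariantly a direct sum of copies of $(M_0^k/M_0^{k+N})_k$. So \eqref{eq:window} holds for $M$ as well.

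\emph{Step 3: successive approximation.} The group $G_K/I_K$ has cohomological dimension one, so $H^q(K,\Fil_\tau^i/\Fil_\tau^{i+N})$ is $c'$-null, where
\[
c'=4c+8=12p^{j+2}+8<p^{j+6}=N .
\]
A continuous cocycle $z$ in $\W_\tau(M)$ takes values in some $\W_\tau(M)^i$, by compactness. We can therefore write $z=db+z'$, where $b$ takes values in $\W_\tau(M)^{i-c'}$ and $z'$ in $\W_\tau(M)^{i+1}$. Repeating this with $z'$ and summing the cochains $b$ shows that $z$ is a coboundary. For $q=0$ it shows that $z=0$.
\end{proof}

\subsection{Proof of the theorem}\label{ss:proof}

It remains to prove Proposition \ref{prop:key}. Put $\kappa=p^{j+2}$ and $\sigma=\gamma^{\kappa/p^h}$.

\begin{lemma}\label{lem:breaks}
The field $\Et$ is the completed perfection of a $\gamma$-stable subfield $\E=\overline\FF_p((u))$ such that
\[
\beta:=v\Bigl(\frac{\sigma u}u-1\Bigr)=\frac{p\kappa}{p-1}-\delta,\qquad v\Bigl(\frac{\sigma^pu}u-1\Bigr)=\beta+p\kappa,\qquad 0\le\delta<\frac{p^{j+1}}{p-1}.
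\]
\end{lemma}

\begin{proof}
Write $e=e_K$. The character $\tilde\eta$ defines a totally ramified $\ZZ_p$-extension of the completed maximal unramified extension of $K$. Let $\psi$ be its Herbrand function. For $k\ge h$, let $u_k$ be the upper ramification break of $\gamma^{p^{k-h}}$. We use three classical facts.
\begin{itemize}
\item If $u_k>e/(p-1)$, then $u_{k+1}=u_k+e$ \cite{Mar,Sen72}.
\item The number $\psi(u_k)$ is the break of a cyclic extension of degree $p$ of a field of absolute ramification index $ep^{k-h}$. So $0<\psi(u_k)\le ep^{k-h+1}/(p-1)$ \cite[Ch.~IV]{Ser}.
\item The field of norms embeds in $\Et$ with dense perfection. Its uniformizers have valuation $1/e$, and $\gamma^{p^{k-h}}$ acts on it with lower break $\psi(u_k)$ \cite[\S\S3.3, 4.2, 4.3]{Win}.
\end{itemize}
Let $\E$ be the $p^h$-th power of the field of norms. Then $\beta_k:=v(\gamma^{p^{k-h}}u/u-1)$ equals $p^h\psi(u_k)/e$, so $0<\beta_j\le p^{j+1}/(p-1)$. Since $\eta$ is $j$-ramified, $u_j\ge2e$. For $k\ge j$ we therefore have $\psi(u_{k+1})-\psi(u_k)=p^{k+1-h}e$, that is, $\beta_{k+1}-\beta_k=p^{k+1}$. Hence $\delta=p^{k+1}/(p-1)-\beta_k$ is independent of $k\ge j$.
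\end{proof}

Put $\ell=(\beta+p\kappa)-(p-1)\beta=\frac{p\kappa}{p-1}+(p-2)\delta$. Since $\delta<\kappa/(p-1)$ and $\delta<\kappa/2$, we have
\begin{equation}\label{eq:ineq}
\ell<2\beta,\qquad \ell/p<\tau\kappa<\beta .
\end{equation}

\begin{lemma}\label{lem:der}
The operator $\sigma-1$ gains $\beta$ on $\E$. It is invertible with loss $\ell$ on $\E/\E^p$.
\end{lemma}

\begin{proof}
Let $\partial=(\sigma u-u)\,d/du$. Expanding $\sigma(u^n)$ shows that $\partial$ gains $\beta$ and that $\sigma-1-\partial$ gains $2\beta$. This gives the first claim. It also shows that $(\sigma-1)^p-\partial^p$ gains $(p+1)\beta$, which exceeds $\beta+p\kappa$ because $\ell<2\beta$. As $(\sigma-1)^p=\sigma^p-1$, we get $v(\partial^pu)=v(u)+\beta+p\kappa$.

Now $\partial^p$ is a derivation, so $\partial^p=b\partial$ for some $b\in\E$, and $v(b)=p\kappa$. Since $\partial$ commutes with $\partial^p$, we have $\partial b=0$, so $b\in\E^p$. Then $\partial(\partial^{p-1}x-bx)=0$ for all $x$, and hence $\partial^{p-1}=b$ on $\E/\E^p$. On this quotient $\partial$ has the inverse $b^{-1}\partial^{p-2}$, with loss $p\kappa-(p-2)\beta=\ell$. As $\sigma-1-\partial$ gains $2\beta>\ell$, a geometric series gives the same loss for $\sigma-1$.
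\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Frobenius, $\sigma-1$ is invertible on $\E^{1/p^n}/\E^{1/p^{n-1}}$ with loss $\ell/p^n$. Adding losses and completing, it is invertible on $\Et/\E^{1/p}$ with loss $\sum_{n\ge2}\ell/p^n\le\ell/p$. In characteristic $p$,
\[
\Delta^{\kappa/p^h}=(\sigma-1)+X^\kappa\sigma .
\]
The second term is bijective and raises valuations by exactly $\kappa$. On $Y(\E)$ the first term gains $\beta/\tau>\kappa$, by \eqref{eq:ineq}. On $Y(\E^{1/p}/\E)$ and on $Y(\Et/\E^{1/p})$ the first term is invertible with loss $\ell/(p\tau)<\kappa$. In all three cases the sum is invertible with loss $\kappa$.

These three spaces are the graded pieces of a filtration of $Y(\Et)$. So $\Delta^{\kappa/p^h}$ is invertible on $Y(\Et)$ with loss $3\kappa$. Since $\Delta$ gains $0$, the same holds for $\Delta$.
\end{proof}

\section{Sectors}

Let $G$ be a compact $p$-adic Lie group of dimension $d\ge1$, let $G_0$ be an open normal uniform subgroup, and put $G_n=G_0^{p^n}$. Given $j$, we write
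\[
N=p^{j+6},\qquad a=j+7,
\]
and we let $m\ge2N$. We have $[G_m,G_n]\subset G_{m+n}$, and the $p^k$-th power map identifies $G_m/G_{m+a}\cong(\ZZ/p^a)^d$ with $G_{m+k}/G_{m+k+a}$ \cite{DDMS}. A \emph{direction} is a surjective homomorphism $\eta\colon G_m\to\ZZ/p^a$.

\subsection{Ramified directions}

Let $\rho\colon G_K\to G$ be a continuous homomorphism with $\rho(I_K)$ infinite, and let $K_m$ be the fixed field of $\rho^{-1}(G_m)$. We call a direction $\eta$ \emph{ramified} if the character $\eta\circ\rho$ of $G_{K_m}$ is $j$-ramified.

\begin{proposition}\label{prop:sen}
There is an integer $c$ with the following property. For $j\ge c$ and all large $m$, the proportion of directions that are not ramified is at most $p^{c-j}$, and it is zero if $\rho(I_K)$ is open. The same $c$ and $m$ work for all $G$-conjugates of $\rho$.
\end{proposition}

\begin{proof}
Write $e=e_K$. Sen's theorem \cite{Sen72} gives a constant $b$ such that
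\[
\rho(G_K^{ne+b})\subset\rho(I_K)\cap G_n\subset\rho(G_K^{ne-b})\qquad(n\gg0).
\]
So the Herbrand function $\psi_{K_m/K}$ has slope $e_{K_m}/e$ beyond $me+b$, and $\psi_{K_m/K}(me+b+2e)\ge2e_{K_m}$. Hence $G_{K_m}^{2e_{K_m}}$ contains $G_K^{me+b+2e}$. Its image therefore contains $\rho(I_K)\cap G_{m+c}$, for a $c$ independent of $m$. If $\rho(I_K)$ is open, this group is $G_{m+c}$ for large $m$, and every $\eta$ is ramified.

In general, for large $m$ there is $g\in\rho(I_K)\cap G_m$ outside $G_{m+1}$. Using $g^{p^c}$, we see that $\eta$ is ramified unless $p^{j-c+1}$ divides $\eta(g)$. This divisibility holds for a proportion $p^{c-j-1}$ of all homomorphisms $G_m\to\ZZ/p^a$, and at least half of all homomorphisms are surjective. The last assertion holds because the $G_n$ are normal.
\end{proof}

\begin{remark}
Let $\xi\colon\log G_0\to\ZZ_p$ be a surjective linear form. It defines directions $\eta=\xi(p^{-m}\log(\cdot))\bmod p^a$. By the proof above, these are ramified for large $j$ and $m$ if and only if $\xi$ is nonzero on the Lie algebra of $\rho(I_K)$. That Lie algebra is the smallest $\QQ_p$-subspace whose $\C$-span contains the Sen operator $\Theta$ \cite{Sen80}. So the condition is $\xi(\Theta)\ne0$.
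\end{remark}

\subsection{The ring of a sector}\label{ss:ring}

Let $\Lambda=\ZZ_p[[G_m]]$, with maximal ideal $\mathfrak m$. Fix a direction $\eta$ and generators $g_1,\dots,g_d$ of $G_m$ with $\eta(g_1)=1$ and $\eta(g_i)=0$ for $i>1$. For an integer $r\ge N$, give $p$ the weight $r$, give $g_1-1$ the weight $1$, and give the other $g_i-1$ the weight $N$. Let $\Fil^i_r\Lambda$ be the closed span of the words of weight $\ge i$ in these elements. Write $X_0,X_1,\dots,X_d$ for their symbols.

\begin{lemma}
The ring $\gr_r\Lambda$ is the polynomial ring $\FF_p[X_0,\dots,X_d]$.
\end{lemma}

\begin{proof}
Commutators in $G_m$ are $p^m$-th powers in $G_m$. So $g_ig_k-g_kg_i\in\mathfrak m^{m+1}\subset\Fil_r^{2N+1}\Lambda$, and $\gr_r\Lambda$ is a quotient of the polynomial ring. The length of $\Lambda/\mathfrak m^i$ grows like $i^{d+1}$ \cite[Ch.~7]{DDMS}, and $\Fil_r^{ri}\Lambda\subset\mathfrak m^i$. A proper quotient would have smaller growth.
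\end{proof}

Let $\Lambda_\eta$ be the algebraic microlocalization of $(\Lambda,\Fil_N)$ at the powers of $X_1$ \cite{vdE,LvO}. It is a complete filtered ring with
\[
\gr\,\Lambda_\eta=\FF_p[X_0,X_1^{\pm1},X_2,\dots,X_d].
\]
A filtered homomorphism from $\Lambda$ to a complete filtered ring $R$ extends to $\Lambda_\eta$ if it sends $X_1$ to a unit of $\gr\,R$. As its graded ring is a noetherian domain, $\Lambda_\eta$ is a noetherian domain, and submodules of $\Lambda_\eta^{\oplus k}$ are closed. Ranks of modules are taken over its skew field of fractions.

Filter each finitely generated left $\Lambda_\eta$-module as a quotient of some $\Lambda_\eta^{\oplus k}$. All linear maps between such modules are then bounded. Writing $g\in G_m$ as $g_1^{x_1}\cdots g_d^{x_d}$, we see that $g\equiv g_1^{\eta(g)}$ and $p\equiv0$ modulo $\Fil^N\Lambda_\eta$. Hence, \emph{if $\eta$ is ramified, every finitely generated $\Lambda_\eta$-module is a sectorial $G_{K_m}$-module}, with $X=g_1-1$.

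For $r\ge N$, let $\Lambda_{\eta,r}$ be the completion of $\Lambda_\eta[1/p]$ for the filtration $\sum_{k\ge0}p^{-k}\Fil^{i+kr}\Lambda_\eta$. It is Banach, and it is sectorial when $\eta$ is ramified, for the same reason. Put $\mathcal R_\eta=\varprojlim_r\Lambda_{\eta,r}$. For $d=1$ this is the ring of analytic functions on the annulus $|p|^{1/N}\le|g_1-1|<1$.

\subsection{Artin representations}

Let $n\ge a$. The subgroup $Z_n=G_{m+n-a}/G_{m+n}$ is central in $G_m/G_{m+n}$. It has the character $g^{p^{n-a}}\mapsto\zeta^{\eta(g)}$, where $\zeta$ has order $p^a$. Put
\[
R^\circ_{n,\eta}=\ZZ_p[G_m/G_{m+n}]\otimes_{\ZZ_p[Z_n]}\ZZ_p[\zeta],\qquad R_{n,\eta}=R_{n,\eta}^\circ[1/p].
\]
Then $R_{n,\eta}^\circ$ is free of rank $r_np^{(d-1)(n-a)}$ over $\ZZ_p$. With $\eta$ running through the directions up to units,
\begin{equation}\label{eq:decomp}
\QQ_p[G_m/G_{m+n}]=\QQ_p[G_m/G_{m+n-1}]\oplus\bigoplus_\eta R_{n,\eta}.
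\end{equation}

\begin{proposition}\label{prop:artin}
The ring $R=R_{n,\eta}$ has a filtration with $pR^i=R^{i+r_n}$ and
\[
\gr\,R=\FF_p[X_1^{\pm1},X_2,\dots,X_d]/(X_2^{p^{n-a}},\dots,X_d^{p^{n-a}}).
\]
The map $\Lambda\to R$ extends to filtered surjections from $\Lambda_\eta$ and from $\Lambda_{\eta,r}$ for $r\ge r_n$. The quotient filtration from $\Lambda_\eta$ differs from $(R^i)$ by a bounded shift. If $\eta$ is ramified, every quotient module of $R$ is sectorial of level $n$.
\end{proposition}

\begin{proof}
Give $R^\circ=R^\circ_{n,\eta}$ the quotient of the filtration $\Fil_{r_n}$. The cyclotomic polynomial $\Phi_{p^n}(g_1)$ and the elements $g_i^{p^{n-a}}-1$ for $i>1$ vanish in $R^\circ$. Their symbols are $X_1^{r_n}+X_0$ and $X_i^{p^{n-a}}$, because $Np^{n-a}=p^{n-1}\le r_n$. So there is a surjection
\[
\mathcal P=\FF_p[X_1,\dots,X_d]/(X_2^{p^{n-a}},\dots,X_d^{p^{n-a}})\longrightarrow\gr\,R^\circ .
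\]
In particular $\gr\,R^\circ$ is finite over $\FF_p[X_0]$, so $\Fil^{i+r_n}R^\circ=p\Fil^iR^\circ$ for large $i$. Thus $r_n$ consecutive graded pieces of large degree have total dimension $\rk_{\ZZ_p}R^\circ=r_np^{(d-1)(n-a)}$. The same count holds for $\mathcal P$. So the surjection is bijective in large degrees, and then in all degrees because $X_1$ is not a zero divisor in $\mathcal P$.

Inverting $p$ gives the filtration on $R$, and the universal property gives the map from $\Lambda_\eta$. It is onto because $(g_1-1)^{r_n}/p$ is a unit of $R^\circ$. It extends to $\Lambda_{\eta,r}$ because $p^{-1}\in R^{-r}$. Both filtrations on $R$ have the form $(g_1-1)^i\cdot(\text{a lattice})$, so they differ by a bounded shift. The last assertion follows as in \S\ref{ss:ring}.
\end{proof}

The next lemma is Harris's estimate \cite{Har} for a sector.

\begin{lemma}\label{lem:harris}
For every finitely generated $\Lambda_\eta$-module $U$,
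\[
\dim\Hom_{\Lambda_\eta}(U,R_{n,\eta})=\rk(U)\dim R_{n,\eta}+O(p^{(d-1)n}).
\]
If $d=1$, the error vanishes for large $n$.
\end{lemma}

\begin{proof}
We first bound the cokernel of left multiplication by a nonzero $\lambda\in\Lambda_\eta$ on $R=R_{n,\eta}$. Dividing by a power of $p$, we may assume $\lambda\notin p\Lambda_\eta$. Since $p\Lambda_\eta$ is closed, the coset $\lambda+p\Lambda_\eta$ has an element $\lambda'$ of maximal degree. Its symbol has nonzero reduction $\bar\lambda$ modulo $X_0$.

In $R$ the element $p$ has degree $r_n$, which tends to infinity. So for large $n$, the element $\lambda$ acts on $\gr\,R$ as $\bar\lambda$. Each graded piece of $R/\lambda R$ is therefore a quotient of
\[
\FF_p[X_2,\dots,X_d]\big/\bigl(\bar\lambda(1,X_2,\dots,X_d),\,X_2^{p^{n-a}},\dots,X_d^{p^{n-a}}\bigr).
\]
Considering the leading monomial of $\bar\lambda$ shows that this space has dimension $O(p^{(d-2)n})$, and is zero if $d=1$. The $\QQ_p$-dimension of $R/\lambda R$ is the total dimension of $r_n$ consecutive graded pieces, so it is $O(p^{(d-1)n})$.

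The same bound follows for a square matrix over $\Lambda_\eta$ that is invertible over the skew field, since it divides a nonzero scalar matrix. Now $\Hom(U,R)$ is the kernel of a presentation matrix of $U$ acting on a power of $R$. This matrix becomes diagonal after multiplication on both sides by such square matrices, and the lemma follows.
\end{proof}

\subsection{Cohomology over a sector}

\begin{lemma}\label{lem:complex}
Let $\mathcal G$ be the absolute Galois group of a $p$-adic field, or a group $G_{F,S}$, with a continuous homomorphism to $G_m$. Let $T$ be a $\ZZ_p$-lattice with a continuous action of $\mathcal G$. There is a complex $P^\bullet$ of free right $\Lambda$-modules, of finite ranks $\dim H^q(\mathcal G,T/p)$, such that
\[
H^q(\mathcal G,T\otimes M)=H^q(P^\bullet\otimes_\Lambda M),
\]
functorially in complete filtered $\Lambda$-modules $M$.
\end{lemma}

\begin{proof}
The continuous cochain complex is $\Hom_{\Lambda,\mathrm{cont}}(B_\bullet,M)$, where $B_q=\Lambda\widehat\otimes\ZZ_p[[\mathcal G^q]]\otimes T^*$. This is a complex of projective profinite modules over the local ring $\Lambda$. It is therefore homotopy equivalent to such a complex whose differentials vanish modulo $\mathfrak m$. Taking $M=\FF_p$ shows that the terms of the latter are free of the stated finite ranks. Let $P^\bullet$ be its dual.
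\end{proof}

An additive functor on finitely generated $\Lambda_\eta$-modules is \emph{coherent} if it is the cokernel of a morphism $\Hom(U_1,-)\to\Hom(U_0,-)$ with $U_0,U_1$ finitely generated. Kernels and cokernels of morphisms of coherent functors are coherent \cite{Aus}. By Lemma \ref{lem:complex}, the functor $H^1(\mathcal G,T\otimes-)$ is coherent.

\begin{corollary}\label{cor:coh}
If $\mathcal F$ is coherent, then $\dim\mathcal F(R_{n,\eta})=\rk\mathcal F(\Lambda_\eta)\cdot\dim R_{n,\eta}$ up to an error as in Lemma \ref{lem:harris}.
\end{corollary}

\begin{proof}
By Yoneda's lemma, a presentation of $\mathcal F$ comes from a map $U_0\to U_1$. If $U_2$ is its cokernel, then
\[
0\to\Hom(U_2,-)\to\Hom(U_1,-)\to\Hom(U_0,-)\to\mathcal F\to0
\]
is exact. Evaluate at $R_{n,\eta}$ and at $\Lambda_\eta$, and apply Lemma \ref{lem:harris}.
\end{proof}

\section{The big logarithm}

In this section $I=[\tau,p\tau]$.

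\subsection{Cutting the curve}

\begin{lemma}\label{lem:AS}
For every filtered $G_K$-module $M$ and every $i$, the following sequence is exact:
\[
0\to M/M^i\to(\W\otimes M)/\Fil_I^i\xrightarrow{\ \varphi-1\ }(\W\otimes M)/\Fil^i_{p\tau}\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, $\Fil_I^i\cap(\W\otimes M^k)$ is the sum of the terms of index $\ge k$ in the definition of $\Fil_I^i$, and likewise for $p\tau$. Filter the sequence by the images of $M^k$ and $\W\otimes M^k$, and put $c=(i-k)p\tau$. The $k$-th graded piece is $\gr^kM$ tensored with
\begin{align*}
0\to\FF_p\to\C^\flat/\ba(c)&\xrightarrow{x^p-x}\C^\flat/\ba(c)\to0&&\text{if }c>0,\\
0\to\C^\flat/\ba(c/p)&\xrightarrow{x^p-x}\C^\flat/\ba(c)\to0&&\text{if }c\le0 .
\end{align*}
These sequences are exact. For $b\ge0$ they remain exact when the two copies of $\C^\flat$ are replaced by the images of $\ba(-b)$ and $\ba(-pb)$.

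Consider the subsequence formed by the images of $M^{k_0}$, $\fa(-b)\otimes M^{k_0}$ and $\fa(-pb)\otimes M^{k_0}$. These images vanish for large $k_0$. So for any $k_0$ the subsequence has a finite filtration whose graded pieces are the exact sequences just described, and it is exact. Take the union over $b$ and $k_0$.
\end{proof}

\begin{theorem}\label{thm:cut}
If $M$ is sectorial, then $\res\colon H^q(K,M)\to H^q(K,\W_I(M))$ is an isomorphism for all $q$.
\end{theorem}

\begin{proof}
Take continuous cochains in Lemma \ref{lem:AS} and pass to the limit over $i$. The transition maps are surjective, so we get a long exact sequence relating $M$, $\W_I(M)$ and $\W_{p\tau}(M)$. The last module is isomorphic to $\W_\tau(M)$, which has no cohomology by Theorem \ref{thm:van}.
\end{proof}

Since $\mathcal O_{K_0}\subset\W^{G_K}$, this makes $H^1(K,M)$ an $\mathcal O_{K_0}$-module, functorially in sectorial $M$.

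\subsection{The Bloch--Kato maps}

\begin{lemma}\label{lem:B}
If $M$ is Banach, the action of $\W$ on $\W_I(M)$ extends continuously to $\B$. If moreover $pM^i=M^{i+r}$ for all $i$, then $\W_{I'}(M)=\B_{rI'}\widehat\otimes M$ for every interval $I'$.
\end{lemma}

\begin{proof}
The function $c_I$ is subadditive, so $[x]$ raises $\Fil_I$ by $i$ if $v(x)\ge c_I(i)$. Suppose $p^{-1}M^i\subset M^{i-r}$ for all $i$, and let $J=[\tau,p\tau r]$. If $v_J(\sum p^k[x_k])\ge0$, then $v(x_k)\ge c_I(-k)$ for $k\ge0$, and $v(x_k)\ge c_I(-kr)$ for $k<0$. Such elements therefore preserve $\Fil_I$, and the action extends to $\B_J$.

In the second case $\Fil_{I'}^{ir}=p^i\Fil_{I'}^0$. Up to a bounded power of $p$, the module $\Fil^0_{I'}$ agrees with $\sum_k\fa(c_{I'}(-kr))\otimes p^kM^0$. This is the unit ball of $v_{rI'}$ in $\W[1/p]$, tensored with $M^0$.
\end{proof}

Let $J_n=r_nI=[p^{n-1}(p+1)/2,\ p^n(p+1)/2]$, so that $J_n\cap p^{\ZZ}=\{p^n\}$. For any de Rham representation $U$, we still write $\res$ for the map $H^1(K,U)\to H^1(K,\B_{J_n}\otimes U)$. Let $\partial_U\colon\D_{\dR}(U)\to H^1(K,\B_{J_n}\otimes U)$ be the connecting map of \eqref{eq:pole}. On $\B_e$, the map $\iota_n$ is the usual inclusion into $\B_{\dR}$. Hence
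\begin{equation}\label{eq:BK}
\res(\exp_Ux)=\partial_U(x),\qquad \iota_n(\res\,z)=\exp_U^*(z)\cup\log\chi .
\end{equation}

\begin{proposition}\label{prop:semilinear}
Let $M$ be sectorial, de Rham and of level $n$. For $\alpha\in K_0$,
\[
\exp_M(\alpha x)=\varphi^n(\alpha)\exp_M(x),\qquad\exp_M^*(\alpha z)=\varphi^{-n}(\alpha)\exp^*_M(z).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:B}, $\W_I(M)=\B_{J_n}\otimes M$. Apply \eqref{eq:BK}, noting that $\iota_n$ restricts to $\varphi^{-n}$ on $K_0$.
\end{proof}

\subsection{Statement and proof of the main theorem}

Let $V$ be crystalline with weights $\ge0$. Put $D=\D_{\cris}(V)$ and $D^*=\D_{\cris}(V^*)$. For a sectorial Banach module $M$, define the \emph{big logarithm} $\mathcal L_{V,M}$ as the composite
\[
H^1(K,V\otimes M)\to H^1(K,V\otimes\W_I(M))\to D\otimes_{K_0}H^1(K,\W_I(M))\cong D\otimes_{K_0}H^1(K,M).
\]
The second arrow comes from \eqref{eq:comp} and Lemma \ref{lem:B}, and the isomorphism is Theorem \ref{thm:cut}.

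Call $V$ \emph{residually trivial} if $G_K$ acts trivially modulo $p$ on some lattice in $V$. This holds after a finite extension of $K$. In that case $V^*\otimes M$ is sectorial, and the transpose of \eqref{eq:comp} defines in the same way the \emph{big exponential}
\[
\Omega_{V^*,M}\colon D^*\otimes_{K_0}H^1(K,M)\to H^1(K,V^*\otimes M).
\]

\begin{theorem}\label{thm:PR}
The maps $\mathcal L$ and $\Omega$ are functorial in $M$ and have the following properties, where $V$ is assumed residually trivial whenever $\Omega$ appears.
\begin{enumerate}
\item If $M$ is de Rham of level $n$, then
\begin{gather*}
\exp^*_{V\otimes M}=(\varphi^{-n}\otimes\exp_M^*)\circ\mathcal L_{V,M},\qquad
\mathcal L_{V,M}\circ\exp_{V\otimes M}=\varphi^n\otimes\exp_M,\\
\exp_{V^*\otimes M}=\Omega_{V^*,M}\circ(\varphi^n\otimes\exp_M).
\end{gather*}
\item Let $M$ and $M'$ be sectorial Banach modules on which $p$ shifts the filtration by exactly the same $r$. Let $M\times M'\to\QQ_p(1)$ be a continuous equivariant pairing. For $z\in H^1(K,V\otimes M)$, $z'\in H^1(K,M')$ and $\omega\in D^*$, the Tate pairings satisfy
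\[
\bigl\langle(\omega\otimes1)\mathcal L_{V,M}(z),\,z'\bigr\rangle=\bigl\langle z,\,\Omega_{V^*,M'}(\omega\otimes z')\bigr\rangle .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Functoriality is clear from the construction.

For (1), the tensor products of maps are well defined by Proposition \ref{prop:semilinear}. The comparison isomorphism commutes with $\varphi$. So under $\B_{J_n}[1/t]\otimes V=\B_{J_n}[1/t]\otimes_{K_0}D$, the map $\iota_n\otimes1$ on the left is $\iota_n\otimes\varphi^{-n}$ on the right. The first formula now follows from the second half of \eqref{eq:BK}. Also, \eqref{eq:comp} and its transpose induce morphisms between the corresponding sequences \eqref{eq:pole}. The other two formulas follow from the first half of \eqref{eq:BK} and the naturality of connecting maps.

For (2), put $s=r\tau$ and $J=[s,ps]$. Consider the complex of $\B_J$-modules $\B_c=[\B_J\to\B_s\oplus\B_{ps}]$ given by restriction. The map $(x,y)\mapsto\varphi(x)-y$ defines a morphism from $\B_c$ to $[\B_J\xrightarrow{\varphi-1}\B_{ps}]$. The latter complex is a resolution of $\QQ_p$, by Lemmas \ref{lem:AS} and \ref{lem:B}. For every Banach representation $U$ we thus get
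\[
\epsilon\colon H^q(K,\B_c\widehat\otimes U)\to H^q(K,U),
\]
and $\res\circ\epsilon$ is induced by the projection $\B_c\to\B_J$. For $U=M$ or $V\otimes M$, this projection is an isomorphism on cohomology by Theorem \ref{thm:van}. So $\epsilon$ is an isomorphism as well.

Let $U'$ be $M'$ or $V^*\otimes M'$, respectively. The map $\epsilon$ commutes with cup product by $H^1(K,U')$. Hence
\[
\epsilon(y)\cup y'=\epsilon(y\cup\res\,y')\quad\text{in }H^2(K,\QQ_p(1)),
\]
where the right side uses the $\B_J$-bilinear pairing $(\B_c\widehat\otimes U)\times(\B_J\widehat\otimes U')\to\B_c(1)$. Now $\omega$ is a $\B$-linear equivariant map $\B\otimes V\to\B$. Writing $z=\epsilon(y)$, we have $(\omega\otimes1)\mathcal L(z)=\epsilon(\omega y)$ and $\res\,\Omega(\omega\otimes z')={}^t\omega(\res\,z')$. Both sides of (2) are therefore the invariant of $\epsilon(\omega y\cup\res\,z')$.
\end{proof}

\begin{corollary}\label{cor:PR}
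Theorem \ref{thm:B} holds.
\end{corollary}

\begin{proof}
Here $G_K$ surjects onto $G_m$. Let $P^0\to P^1\to P^2$ be the complex of Lemma \ref{lem:complex} for $T=\ZZ_p$. The cokernel of the transpose of the first map is the trivial module $\ZZ_p$. The cokernel of the second map is $H^2(K,\Lambda)$, which is a quotient of $\ZZ_p$ by local duality. Each is killed by an element $g_1-1-p\alpha$ with $\alpha\in\ZZ_p$, and such an element is a unit of $\Lambda_\eta$.

So after tensoring with $\Lambda_\eta$, the first map is split injective and the second is surjective. Thus $P_\eta$ is finite projective, and $H^1(K,M)=P_\eta\otimes_{\Lambda_\eta}M$ for all complete filtered $\Lambda_\eta$-modules $M$. The rank is $[K:\QQ_p]$ by the Euler characteristic formula.

For a lattice $T\subset V$ we have $H^1_{\mathrm{Iw}}(K_\infty,V)=H^1(K,T\otimes\Lambda)[1/p]$. Map this to $H^1(K,V\otimes\Lambda_{\eta,r})$, apply $\mathcal L_{V,\Lambda_{\eta,r}}$, and take the limit over $r$. This defines $\mathcal L_V$. Linearity follows from functoriality for right multiplications. The interpolation formula follows from Theorem \ref{thm:PR}(1) and functoriality for the maps $\Lambda_{\eta,r}\to R_{n,\eta}\to M$.
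\end{proof}

\section{Arithmetic applications}

Let $A$ be an abelian variety, $T=T_pA$ and $V=T[1/p]$. If $A$ is defined over a $p$-adic field $K$ and $M$ is an Artin representation of $G_K$, we use the following facts from \cite[\S3]{BK}. The Kummer subspace $H^1_f(K,V\otimes M)$ equals both $\im\exp$ and $\ker\exp^*$. Its dimension and its codimension are both $\dim A\cdot[K:\QQ_p]\dim M$. Membership in it can be tested over any finite extension of $K$.

\subsection{Signed local conditions}

Let $L=\QQ_{p^f}$. Suppose that $L\subset K$, that $A[p]$ is rational over $K$, and that the weight one part of $\C\otimes V$ is $\C\otimes_LV^+$ for an $L$-subspace $V^+\subset L\otimes V$. Then $V^+$ is stable under $G_K$. Put $T^+=V^+\cap(\mathcal O_L\otimes T)$. If $M$ is sectorial, so is $T\otimes M$. For $i\in\ZZ/f$ we can therefore define, functorially in $M$,
\[
\mu_i\colon H^1(K,T^+\otimes M)\to\mathcal O_L\otimes H^1(K,T\otimes M)\xrightarrow{\ \alpha\otimes z\,\mapsto\,\varphi^i(\alpha)z\ }H^1(K,T\otimes M).
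\]
The images of the $\mu_i$ are the \emph{signed local conditions}. They satisfy an exact control theorem.

\begin{proposition}\label{prop:signed}
If $M$ is a sectorial Artin representation of level $n\equiv i\pmod f$, then $\im\mu_i=H^1_f(K,V\otimes M)$.
\end{proposition}

\begin{proof}
Put $U=V\otimes M$ and $U^+=V^+\otimes M$. Let $\nu\colon\D_{\dR}(U^+)\subset L\otimes\D_{\dR}(U)\to\D_{\dR}(U)$ be multiplication. By Proposition \ref{prop:semilinear},
\[
\mu_i\circ\exp_{U^+}=\exp_U\circ\,\nu,\qquad\exp_U^*\circ\,\mu_i=\nu\circ\exp_{U^+}^* .
\]
Both representations have weights in $\{0,1\}$. On graded pieces, $\nu$ is induced by the map $\C\otimes U^+\to\C\otimes U$, whose image is the weight one part. So $\nu$ vanishes on $\Fil^0=\gr^0$ and is surjective on $\gr^{-1}$. Hence $\im\exp_U\subset\im\mu_i\subset\ker\exp_U^*$, and the outer terms both equal $H^1_f$.
\end{proof}

\begin{example}\label{ex:pm}
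Let $A/\QQ$ be an elliptic curve with good reduction and $a_p=0$, and let $f=2$. Write $[\alpha]$ for the action of $\alpha\in\mathcal O_L$ on $T$, normalized so that $[\alpha]=\alpha$ on $V^+$. By functoriality it commutes with the action of $\mathcal O_{K_0}$ on $H^1(K,T\otimes M)$. Hence $[\alpha]=\varphi^i(\alpha)$ on $\im\mu_i$. Choosing $\alpha$ with $\varphi(\alpha)-\alpha$ a unit shows that $\im\mu_0\cap\im\mu_1=0$ for every sectorial $M$.
\end{example}

We also need the case where the tower is unramified.

\begin{lemma}\label{lem:unr}
Let $A$ be any abelian variety over $K$, and let $G_K\to G_m$ be unramified. There is a coherent subfunctor $\mathcal H$ of $H^1(K,T\otimes-)$ such that $\mathcal H(M)=H^1_f(K,V\otimes M)$ whenever $M$ is an Artin representation.
\end{lemma}

\begin{proof}
Let $\Pi$ be the image of $G_K$, which is trivial or isomorphic to $\ZZ_p$, and let $K_k$ be the corresponding layers. Let $\mathcal N\subset H^1(K,T\otimes\ZZ_p[[\Pi]])$ be the module of norm-compatible sequences of Kummer classes. It has finitely many generators $z_1,\dots,z_l$ over $\ZZ_p[[\Pi]]$. It spans each $H^1_f(K_k,V)$, because norm maps in unramified extensions are surjective on the points of the formal group.

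Each $x\in M$ gives a map $\ZZ_p[[\Pi]]\to M$, $\lambda\mapsto\lambda x$. Let $\mathcal H(M)$ be the image of
\[
M^{\oplus l}\to H^1(K,T\otimes M),\qquad(x_k)\mapsto\sum_k(x_k)_*z_k .
\]
This functor is coherent. If $M$ is Artin, then for large $k$ these maps factor through $\ZZ_p[\mathrm{Gal}(K_k/K)]$, and $M$ is a direct summand of a power of $\QQ_p[\mathrm{Gal}(K_k/K)]$. The claim follows from Shapiro's lemma.
\end{proof}

\subsection{Growth of Selmer groups}\label{ss:global}

\begin{proof}[Proof of Theorem \ref{thm:C}]
\emph{Step 1: local fields.} For each prime $\mathfrak p\mid p$ of $F$ that is infinitely ramified in $F_\infty$, fix a finite Galois extension $K^{\mathfrak p}/F_{\mathfrak p}$ that contains $\QQ_{p^f}$ and over which $A[p]$ is rational. The primes of $F_\infty$ above $\mathfrak p$ give conjugate homomorphisms $G_{K^{\mathfrak p}}\to G$. Let $c$ be a constant for which Proposition \ref{prop:sen} holds for all of them.

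Fix $j\ge c$. Take $m\ge2N$ large enough for that proposition, and such that the remaining primes above $p$ are unramified in $F_\infty/F_m$. For each prime $w$ of $F_m$ above an infinitely ramified $\mathfrak p$, we obtain a finite extension $K_w=K_m^{\mathfrak p}$ of $F_{m,w}$ and a map $G_{K_w}\to G_m$. Call the pair $(\eta,w)$ \emph{good} if $\eta$ is ramified for this map, and \emph{bad} otherwise. For each $w$, at most a proportion $p^{c-j}$ of the directions are bad.

\emph{Step 2: decomposition into sectors.} For an Artin representation $M$ of $G_m$, let $\Sel(M)$ be the space of classes in $H^1(G_{F_m,S},V\otimes M)$ that lie in $H^1_f$ at all $w\mid p$. The local groups $H^1(F_{m,w},V\otimes M)$ vanish for $w\nmid p$. So Shapiro's lemma and \eqref{eq:decomp} give
\[
\sel(F_{m+n})-\sel(F_{m+n-1})=\sum_\eta\dim\Sel(R_{n,\eta}).
\]
Put $b_n=[F_{m+n}:\QQ]-[F_{m+n-1}:\QQ]=[F_m:\QQ]\sum_\eta\dim R_{n,\eta}$.

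\emph{Step 3: signed Selmer functors.} For $i\in\ZZ/f$ and a finitely generated $\Lambda_\eta$-module $M$, let $\mathcal S_{\eta,i}(M)\subset H^1(G_{F_m,S},T\otimes M)$ be cut out by the following conditions at the primes $w\mid p$.
\begin{itemize}
\item If $(\eta,w)$ is good, the restriction to $K_w$ lies in $\im\mu_i$.
\item If $w$ is unramified in $F_\infty$, the restriction to $F_{m,w}$ lies in the group $\mathcal H(M)$ of Lemma \ref{lem:unr}.
\item If $(\eta,w)$ is bad, there is no condition.
\end{itemize}
The functor $\mathcal S_{\eta,i}$ is built from coherent functors by kernels and cokernels, so it is coherent. Let $\theta_i\in\QQ$ be the average over $\eta$ of $\rk\mathcal S_{\eta,i}(\Lambda_\eta)/[F_m:\QQ]$. Corollary \ref{cor:coh} gives, for each $i$ and all $n$,
\begin{equation}\label{eq:count}
\sum_\eta\dim\mathcal S_{\eta,i}(R_{n,\eta})=\theta_ib_n+O(p^{(d-1)n}).
\end{equation}

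\emph{Step 4: the limit.} Suppose $n\equiv i\pmod f$. By Propositions \ref{prop:artin} and \ref{prop:signed} and Lemma \ref{lem:unr}, $\mathcal S_{\eta,i}(R_{n,\eta})$ is obtained from $\Sel(R_{n,\eta})$ by dropping the conditions at the bad $w$. Each of these has codimension $\dim A\cdot[F_{m,w}:\QQ_p]\dim R_{n,\eta}$. Therefore
\begin{equation}\label{eq:bad}
0\le\sum_\eta\dim\mathcal S_{\eta,i}(R_{n,\eta})-\sum_\eta\dim\Sel(R_{n,\eta})\le p^{c-j}\dim A\cdot b_n .
\end{equation}
So along each residue class of $n$ modulo $f$, the upper and lower limits of
\[
\frac{\sel(F_n)-\sel(F_{n-1})}{[F_n:\QQ]-[F_{n-1}:\QQ]}
\]
differ by at most $p^{c-j}\dim A$. This sequence does not depend on $j$, and $j$ is arbitrary. Hence it converges along each class $i$ to a limit $c'_i$, and $c'_{m+i}\le\theta_i$. Summing over the layers gives the formula of the theorem, with
\[
c_i=(1-p^{-d})\sum_{k\ge0}c'_{i-k}\,p^{-dk}.
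\]
In particular $\sum_ic_i=\sum_ic'_i$.

In case (1) there are no bad pairs, so the difference in \eqref{eq:bad} is zero. Then $c'_{m+i}=\theta_i$ is rational, and so is each $c_i$. The errors in \eqref{eq:count} sum to $O(p^{(d-1)n})$; for $d=1$ this uses that they eventually vanish.

\emph{Step 5: the inequality.} In case (2), apply both functors $\mathcal S_{\eta,0}$ and $\mathcal S_{\eta,1}$ to the same module $M=R_{n,\eta}$. By Example \ref{ex:pm}, a class in their intersection vanishes over $K_w$, and hence over $F_{m,w}$, at every good $w$. Let $\Sel_0(M)$ be the space of everywhere locally trivial classes. Bounding the local cohomology at the bad pairs as before, we obtain
\begin{multline*}
\sum_\eta\bigl(\dim\mathcal S_{\eta,0}(R_{n,\eta})+\dim\mathcal S_{\eta,1}(R_{n,\eta})\bigr)\\
\le\sum_\eta\bigl(\dim H^1(G_{F_m,S},V\otimes R_{n,\eta})+\dim\Sel_0(R_{n,\eta})\bigr)+2p^{c-j}b_n .
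\end{multline*}
Over each $F_n$, the global Euler characteristic formula gives $\dim H^1-\dim H^2=[F_n:\QQ]$. By Poitou--Tate duality, the locally trivial classes in $H^1$ have dimension at most $\dim H^2$. Under the weak Leopoldt condition, the right side above is thus $(1+2p^{c-j})b_n+o(p^{dn})$. By \eqref{eq:count},
\[
c_0+c_1\le\theta_0+\theta_1\le1+2p^{c-j}.
\]
Letting $j\to\infty$ finishes the proof.
\end{proof}

\end{document}
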